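\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\ad{\operatorname{ad}}
\numberwithin{equation}{section}

\begin{document}

\title{On the general solution of the Mixmaster equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_1,a_2,a_3$ be the scale factors of a vacuum spacetime of Bianchi type VIII or IX. We first identify the formal expansions of the areas $a_ja_k$ about a Kasner solution with tau functions of a generalized Kac--Moody algebra, and prove that for every Brjuno value of the Kasner parameter and all small amplitudes they converge absolutely all the way to the singularity. We then show that Lebesgue almost every solution is given near its singularity by such series. Thus three exponential series with explicit coefficients describe infinitely many Kasner epochs of a typical Mixmaster universe at once. The Belinskii--Khalatnikov--Lifshitz map acts by permuting their terms.
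\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The homogeneous vacuum spacetimes of Bianchi types VIII and IX have been the basic model of a gravitational singularity since the work of Misner \cite{M1} and of Belinskii, Khalatnikov, and Lifshitz \cite{BKL}. In their picture a solution approaches the singularity through infinitely many epochs. In each epoch it is close to a Kasner metric, and successive Kasner metrics are related by a chaotic map. This map can be described by a billiard in the Weyl chamber of a hyperbolic Kac--Moody algebra \cite{DHN}.

Much of this asymptotic picture is now rigorous. Ringstr\"om \cite{R1,R2} proved that generic solutions oscillate forever, and determined the attractor in type IX (see also \cite{HU}). Solutions which follow prescribed sequences of Kasner epochs were constructed in \cite{Be,LHWG,RT}, and B\'eguin and Dutilleul \cite{BD} showed that such solutions fill a set of positive measure. Brehm \cite{Br} proved that almost every solution forms particle horizons. A proof of the BKL conjecture is announced in the recent preprint \cite{X}.

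Far less is known about solving the equations exactly. The known Lorentzian solutions in closed form are the rotationally symmetric ones going back to Taub \cite{T}, and these do not oscillate. The equations fail the Painlev\'e test \cite{LMC} and are not integrable by rational first integrals \cite{MR}. Pavlov \cite{P} observed that they form a Toda lattice whose Cartan matrix is that of a generalized Kac--Moody algebra. To our knowledge, however, no oscillating solution has been written down.

\medskip
\noindent{\bf Kasner series}

In this paper we obtain almost every solution in the form of a convergent series. Throughout, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$. Fix signs $\varepsilon_i=\pm1$ and left-invariant forms with $d\chi^i=-\varepsilon_i\chi^j\wedge\chi^k$. The type is IX if the signs agree, and VIII otherwise. Consider the metric
\[
-(a_1a_2a_3)^2dt^2+\sum_i a_i(t)^2(\chi^i)^2,
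\]
and set $x_i=-\log a_i^2$, $A_i=\varepsilon_ie^{-x_i}$, and $\sigma(y)=y_1y_2+y_2y_3+y_3y_1$. The vacuum equations are
\begin{equation}\label{einstein}
\ddot x_i=A_i^2-(A_j-A_k)^2,\qquad \sigma(\dot x)=U(A):=A_1^2+A_2^2+A_3^2-2\sigma(A)
\end{equation}
(see \cite[\S\S1--2]{RT}). Let $\mathcal P$ be the five-dimensional manifold of data $(x,\dot x)$ which satisfy the second equation and for which $h:=\dot x_1+\dot x_2+\dot x_3>0$. The last condition only orients time, so that the singularity lies at $t=+\infty$ (Lemma~\ref{apriori}).

A {\em Kasner vector} is a vector $p\in\R^3$ with $\sigma(p)=0$ and $\sum p_i>0$. Apart from the multiples of $(0,0,1)$, these are
\begin{equation}\label{kasner}
p=\kappa\,(-u,\ 1+u,\ u+u^2),\qquad \kappa>0,\ u\in\R,
\end{equation}
and $u$ is called the Kasner parameter. Given $z\in\R^3$ with $\varepsilon_iz_i>0$, we put $Z_i=z_ie^{-p_it}$ and look for a solution of the form
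\begin{equation}\label{series}
a_ja_k=|Z_jZ_k|^{1/2}F_i,\qquad F_i=\sum_{m\in\Z_{\ge0}^3}c_{i,m}(p)\,Z^m,\qquad c_{i,0}=1.
\end{equation}
Then $A_i=Z_iF_jF_k/F_i$. In terms of $D=-\sum p_iZ_i\,\partial/\partial Z_i$, the first equation in \eqref{einstein} becomes
\begin{equation}\label{bilinear}
F_iD^2F_i-(DF_i)^2=Z_i^2F_j^2F_k^2-Z_iF_i^2\,(Z_jF_k^2+Z_kF_j^2).
\end{equation}
This expresses $(m\cdot p)^2c_{i,m}$ through coefficients of lower degree. It therefore determines the $c_{i,m}$ as rational functions of $p\in\C^3$, homogeneous of degree $-|m|$, where $|m|=m_1+m_2+m_3$. For instance,
\[
F_1=1+\frac{Z_1^2}{4p_1^2}-\frac{Z_1Z_2}{(p_1+p_2)^2}-\frac{Z_1Z_3}{(p_1+p_3)^2}+\cdots.
\]
A closed formula for all the coefficients is given in \eqref{closed}, and we shall see that they are regular at \eqref{kasner} whenever $u$ is irrational. We call \eqref{series} the {\em Kasner series} with parameters $(p,z)$. The following is our main theorem.

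\begin{theorem}\label{thm-main}
For Lebesgue almost every initial datum in $\mathcal P$, of type VIII or IX, there are a Kasner vector $p$ with irrational parameter, amplitudes $z$, and a time $t_0$ such that the three series \eqref{series} converge absolutely and represent the solution for all $t\ge t_0$.
\end{theorem}

\noindent
The pair $(p,z)$ supplies the five constants of integration. One of the $p_i$ is negative, so the corresponding $Z_i$ grows exponentially, and the Kasner solution about which we expand is a good approximation for one epoch only. The theorem says that the expansion nevertheless remains valid through all later epochs.

The proof rests on a convergence theorem for individual parameters. Recall that an irrational number, whose continued fraction convergents have denominators $q_n$, is a {\em Brjuno number} if $\sum q_n^{-1}\log q_{n+1}<\infty$. Almost all real numbers, and all real algebraic irrationals, have this property.

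\begin{theorem}\label{thm-conv}
Let $p$ be a Kasner vector whose parameter is a Brjuno number. If the $|z_i|$ are nonzero and sufficiently small, then the series \eqref{series} converge absolutely for all $t\ge0$. Their sums are positive and define a solution of \eqref{einstein} with initial datum in $\mathcal P$.
\end{theorem}

The BKL transition rule is only an approximate statement about solutions, but it is an exact statement about the series.

\begin{theorem}\label{thm-sym}
Let $p$ be a Kasner vector with irrational parameter. The substitution
\begin{equation}\label{bkl}
p'=(-p_1,\ p_2+2p_1,\ p_3+2p_1),\qquad
z'=\Big(\frac{4p_1^2}{z_1},\ \frac{z_1^2z_2}{4p_1^2},\ \frac{z_1^2z_3}{4p_1^2}\Big)
\end{equation}
permutes the nonzero terms of each of the three series for the areas $a_ja_k$. The same holds for the two substitutions obtained by permuting the indices.
\end{theorem}

In order to prove Theorem~\ref{thm-conv} we express the $F_i$ through highest weight modules of the algebra noticed in \cite{P}. The formal part of this is the solution of the Toda lattice due to Kostant \cite{Ko} and to Leznov and Saveliev \cite{LS}. It has two consequences here. First, the only small divisors $m\cdot p$ which survive are those for which $m$ comes from a root. An iteration of Brjuno's type \cite{Bj} then gives convergence for small $Z$. Second, since the modules are unitarizable, the series are dominated term by term by positive series which solve a second Toda lattice. That lattice has a positive potential, so its solutions exist for all $t\ge0$, and Landau's theorem on positive series propagates convergence to the whole half-line. This is carried out in Section~\ref{sec:conv}.

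In Section~\ref{sec:ae} we deduce Theorem~\ref{thm-main}. We show that the data which are not reached by a Kasner series are very sparse near the Kasner solutions, and that there is not enough room among them for a set of orbits of positive measure. The use of phase space volume in this problem is due to Brehm \cite{Br}. We combine it with a bound on Misner's adiabatic invariant \cite{M2} and with a theorem from \cite{R1}. Theorem~\ref{thm-sym} is proved in Section~\ref{sec:sym}.

\medskip
\noindent{\bf Remark:} It follows from Theorem~\ref{thm-main} that, for almost every solution, the areas $a_ja_k$ extend holomorphically to a half-plane $\operatorname{Re}t>t_0$. There is no conflict with the non-integrability results above. The series are not asserted to converge outside that half-plane, and $(p,z)$ is not asserted to depend continuously on the data. We do not describe the exceptional null set. Nor do we claim that the Brjuno condition is optimal, although some arithmetic condition is necessary (Proposition~\ref{diverge}). If one sets $Z_3=0$, the system reduces to a Painlev\'e III equation, for whose tau functions expansions of a similar kind are known \cite{GIL}.

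\section{A generalized Kac--Moody algebra}\label{sec:alg}

The potential $U$ is a combination of the six exponentials $e^{-\beta_r\cdot x}$, where
\begin{gather*}
\beta_1=(2,0,0),\quad \beta_2=(0,2,0),\quad \beta_3=(0,0,2),\\
\beta_4=(0,1,1),\quad \beta_5=(1,0,1),\quad \beta_6=(1,1,0).
\end{gather*}
Their Gram matrix for the Lorentzian form $(m,m')=m\cdot m'-\frac12(\sum m_i)(\sum m_i')$ is
\[
\mathsf A=\left(\begin{smallmatrix}
2&-2&-2&-2&0&0\\ -2&2&-2&0&-2&0\\ -2&-2&2&0&0&-2\\
-2&0&0&0&-1&-1\\ 0&-2&0&-1&0&-1\\ 0&0&-2&-1&-1&0
\end{smallmatrix}\right).
\]
Let $\mathfrak g$ be the real generalized Kac--Moody algebra associated to $\mathsf A$ \cite[\S11.13]{K}. We identify its Cartan subalgebra $\mathfrak h$ with $\mathfrak h^*$ by the invariant form. The simple roots $\alpha_1,\dots,\alpha_6$ are linearly independent and have Gram matrix $\mathsf A$, and the Chevalley generators satisfy $[e_r,f_{r'}]=\delta_{rr'}\alpha_r$. Let $\Phi_+$ be the set of positive roots, let $Q_+=\sum\Z_{\ge0}\alpha_r$, and let $\mathfrak n$ be the subalgebra generated by the $f_r$. For $\nu=\sum\nu_r\alpha_r\in Q_+$ we write
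\[
|\nu|=\sum\nu_r,\qquad \bar\nu=\sum\nu_r\beta_r\in\Z_{\ge0}^3,
\]
so that $|\bar\nu|=2|\nu|$ and $(\bar\nu,\bar\nu)=(\nu,\nu)$. Fix $\rho\in\mathfrak h$ with $2(\rho,\alpha_r)=(\alpha_r,\alpha_r)$ for all $r$.

A weight $\Lambda$ is {\em dominant} if the numbers $(\Lambda,\alpha_r)$ are nonnegative, and are integers for $r\le3$. Let $V(\Lambda)$ be the irreducible module with highest weight vector $v_\Lambda$. Elements of $\mathfrak g_{-\nu}$ and of $V(\Lambda)_{\Lambda-\nu}$ are said to have {\em degree} $|\nu|$. Let $X\mapsto X^*$ be the anti-involution which fixes $\mathfrak h$ and exchanges $e_r$ with $f_r$. It defines contravariant forms $\langle\cdot,\cdot\rangle$ on $\mathfrak n$ and $V(\Lambda)$, normalized so that $f_r$ and $v_\Lambda$ have norm one. Distinct weight spaces are orthogonal. We need the following standard facts.

\begin{theorem}[{\cite{Bo}, \cite[\S\S2.2, 2.6, 11.7, 11.13]{K}}]\label{facts}
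Let $\Lambda$ be dominant.
\begin{enumerate}
\item Each $\nu\in\Phi_+$ satisfies $(\nu,\nu)=2$ or $(\nu,\nu)\le0$.
\item For $r\le3$, the elements $e_r$ and $f_r$ are locally nilpotent on $V(\Lambda)$.
\item The contravariant forms on $\mathfrak n$ and $V(\Lambda)$ are positive definite, and $[X^*,X]=\|X\|^2\nu$ for $X\in\mathfrak g_{-\nu}$.
\item If $w\in V(\Lambda)$ has weight $\mu=\Lambda-\nu$, then
\begin{equation}\label{casimir}
2\sum_X\|X^*w\|^2=(\Lambda+\mu+2\rho,\nu)\,\|w\|^2,
\end{equation}
where $X$ runs over an orthonormal basis of $\mathfrak n$ consisting of root vectors.
\end{enumerate}
\end{theorem}

\noindent
(Positivity on $V(\Lambda)$ follows from positivity on $\mathfrak n$ by induction on the degree, because the factor on the right of the Casimir identity \eqref{casimir} is positive for $\nu\ne0$. Indeed, reflections reduce this to the case of dominant $\mu$, where the factor is at least $(\Lambda,\nu)>0$.)

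We extend $\langle\cdot,\cdot\rangle$ bilinearly to the complexifications, and $\|\cdot\|$ as a Hermitian norm. For a formal sum $w=\sum_{\nu\in Q_+}w_\nu$ of weight vectors of $\mathfrak n_\C$ or $V(\Lambda)_\C$, put $\|w\|_s=\sum e^{-s|\nu|}\|w_\nu\|$. The next estimate is of the kind introduced by Kac and Peterson \cite{KP}.

\begin{lemma}\label{lie}
Let $\Lambda$ be dominant, and let $\mathfrak n_\C$ act either on $V(\Lambda)_\C$ or on itself by $\ad$. There is a constant $C_0=C_0(\Lambda)\ge1$ such that
\[
\|Y^dw\|_{s+\delta}\le d!\,\big(C_0\|Y\|_s/\delta\big)^d\,\|w\|_s
\]
for all $Y\in\mathfrak n_\C$, all vectors $w$, and all $d\ge0$, $s\in\R$, $\delta>0$.
\end{lemma}

\begin{proof}
Let $X$ be a root vector of degree $n$ and $w\in V(\Lambda)$ a weight vector of degree $n'$. The factor in \eqref{casimir} is $O(|\nu|^2)$, so taking adjoints gives
\begin{equation}\label{linear}
\|Xw\|\le C(n+n')\|X\|\,\|w\|.
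\end{equation}
Now take $\Lambda_0$ with $(\Lambda_0,\alpha_r)=1$ for all $r$. Then $\|Xv_{\Lambda_0}\|^2=n\|X\|^2$ by Theorem~\ref{facts}(3). If $X'$ is a root vector of degree $n'$, applying \eqref{linear} to both terms of $[X,X']v_{\Lambda_0}$ yields
\[
\sqrt{n+n'}\,\|[X,X']\|\le C(n+n')(\sqrt n+\sqrt{n'})\|X\|\,\|X'\|.
\]
Thus \eqref{linear} holds for the adjoint action too, and it passes to complex vectors after enlarging $C$. Expand $Y^dw$ into products of weight components. A product of total degree $n$ acquires a factor of at most $(Cn)^d\le d!\,(C/\delta)^de^{\delta n}$, and the Lemma follows.
\end{proof}

\section{Convergence of the Kasner series}\label{sec:conv}

For $\omega\in\C^6$ write $\omega(\nu)=\sum\nu_r\omega_r$. Define $M=\sum_{\nu\in Q_+}M_\nu$ in the completed enveloping algebra of $\mathfrak n_\C$ by $M_0=1$ and
\begin{equation}\label{Mdef}
M_\nu(\omega)=\sum_{\alpha_{r_1}+\dots+\alpha_{r_n}=\nu}
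\frac{(-1)^n\,f_{r_1}f_{r_2}\cdots f_{r_n}}{\omega_{r_1}(\omega_{r_1}+\omega_{r_2})\cdots(\omega_{r_1}+\dots+\omega_{r_n})}.
\end{equation}
Put $f=\sum f_r$, and choose $P\in\mathfrak h_\C$ with $(\alpha_r,P)=\omega_r$. For generic $\omega$, the element $M$ is the unique solution with $M_0=1$ of
\begin{equation}\label{conj}
M(P+f)=PM,\qquad\text{that is,}\qquad Mf=-\sum_\nu\omega(\nu)M_\nu .
\end{equation}
Most of the poles in \eqref{Mdef} cancel. To state this precisely, set
\begin{gather*}
\Omega(n)=\min\big(\{1\}\cup\{|\omega(\nu)|:\nu\in\Phi_+,\ |\nu|\le n\}\big),\\
B_n(\omega)=\sum_{\ell\ge0,\ 2^\ell\le n}2^{-\ell}\log\frac1{\Omega(\min(n,2^{\ell+1}))}.
\end{gather*}

\begin{proposition}\label{newton}
For generic $\omega$, the element $M$ is a product of exponentials of elements of $\mathfrak n_\C$ whose degrees tend to infinity. If $n\ge1$ and $\Omega(n)>0$, then the rational functions $M_\nu$ with $|\nu|\le n$ are regular at $\omega$, and for dominant $\Lambda$,
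\[
\sum_{|\nu|=n}\|M_\nu v_\Lambda\|\le e^{n(C+2B_n(\omega))},
\]
where $C$ depends only on $\Lambda$.
\end{proposition}

\begin{proof}
We discard all terms of degree greater than $n$. For $2^\ell\le n$ put
\[
\Omega_\ell=\Omega(\min(n,2^{\ell+1})),\qquad
\delta_\ell=2^{-\ell}\log(4^{\ell+1}C_0/\Omega_\ell)\ge2^{-\ell},\qquad s_{\ell+1}=s_\ell+2\delta_\ell,
\]
where $s_0=\log6$. Starting from $R_0=f$, we construct elements $R_\ell\in\mathfrak n_\C$ with all terms of degree at least $2^\ell$ and with $\|R_\ell\|_{s_\ell}\le1$.

Let $R'=\sum R'_\nu$ be the part of $R_\ell$ of degree less than $2^{\ell+1}$, and put $Y_\ell=-\sum R'_\nu/\omega(\nu)$. Only roots $\nu$ occur in this sum, and $[Y_\ell,P]=-R'$. Hence $e^{\ad Y_\ell}(P+R_\ell)=P+R_{\ell+1}$, where
\[
R_{\ell+1}=R_\ell-R'+\sum_{d\ge1}(\ad Y_\ell)^d\Big(\frac{R_\ell}{d!}-\frac{R'}{(d+1)!}\Big)
\]
has all its terms of degree at least $2^{\ell+1}$. For $s=s_\ell+\delta_\ell$ we have
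\[
\|R_\ell\|_s\le e^{-2^\ell\delta_\ell}=\frac{\Omega_\ell}{4^{\ell+1}C_0}\le\frac14,
\qquad\text{and so}\qquad \frac{C_0\|Y_\ell\|_s}{\delta_\ell}\le2^{-\ell-2}.
\]
Lemma~\ref{lie} now gives $\|R_{\ell+1}\|_{s_{\ell+1}}\le2\cdot\frac14\cdot\frac43\le1$. It also gives
\[
\|e^{Y_\ell}w\|_{s_{\ell+1}}\le(1-2^{-\ell-2})^{-1}\|w\|_{s_\ell},\qquad w\in V(\Lambda)_\C.
\]
The process ends with $R_\ell=0$ once $2^\ell>n$. The product $\cdots e^{Y_1}e^{Y_0}$ solves \eqref{conj}, so it agrees with $M$ up to degree $n$ as a rational function of $\omega$. This proves the assertions on the form and the poles of $M$. Finally, the last $s_\ell$ is at most $C+2B_n(\omega)$, and for it $\|Mv_\Lambda\|_{s_\ell}\le\prod_{d\ge0}(1-2^{-d-2})^{-1}\le2$.
\end{proof}

For dominant $\Lambda$ we define a formal power series in $T=(T_1,\dots,T_6)$ by
\[
\tau_\Lambda=\sum_{\nu\in Q_+}J_{\Lambda,\nu}(\omega)\,T^\nu,\qquad
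J_{\Lambda,\nu}=\langle M_\nu v_\Lambda,M_\nu v_\Lambda\rangle .
\]
It depends on $\Lambda$ only through the six numbers $(\Lambda,\alpha_r)$. The following identity is the one behind the formulas of \cite{Ko,LS}.

\begin{lemma}\label{toda}
We have $\tau_{\Lambda+\Lambda'}=\tau_\Lambda\tau_{\Lambda'}$. With $D=-\sum\omega_rT_r\,\partial/\partial T_r$,
\[
\tau_\Lambda D^2\tau_\Lambda-(D\tau_\Lambda)^2=\sum_{r:\ (\Lambda,\alpha_r)>0}(\Lambda,\alpha_r)\,T_r\,\tau_{2\Lambda-\alpha_r}.
\]
\end{lemma}

\begin{proof}
We may assume that $\omega$ is real and generic. Being a product of exponentials, $M$ acts on a tensor product as $M\otimes M$. The contravariant form on $V(\Lambda)\otimes V(\Lambda')$ is positive definite, so a singular unit vector of weight $\Lambda''$ generates an isometric copy of $V(\Lambda'')$. Applied to $v_\Lambda\otimes v_{\Lambda'}$, this gives the first formula.

Write $v=v_\Lambda$ and $w_r=f_rv\otimes v-v\otimes f_rv$. By \eqref{conj},
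\[
M\sum_rw_r=\sum_{\nu,\nu'}\big(\omega(\nu')-\omega(\nu)\big)\,M_\nu v\otimes M_{\nu'}v.
\]
On each side take the squared norm of the component of weight $2\Lambda-\eta$, multiply by $T^\eta$, and sum over $\eta$. The right side gives $2(\tau_\Lambda D^2\tau_\Lambda-(D\tau_\Lambda)^2)$. The $w_r$ are singular vectors of the distinct weights $2\Lambda-\alpha_r$, so they generate orthogonal submodules. Since $\|w_r\|^2=2(\Lambda,\alpha_r)$, the left side gives $2\sum(\Lambda,\alpha_r)T_r\tau_{2\Lambda-\alpha_r}$.
\end{proof}

Put $\lambda_i=-\frac12\beta_{i+3}$, so that $a_ja_k=e^{\lambda_i\cdot x}$. Choose $\Lambda_i$ with $(\Lambda_i,\alpha_r)=(\lambda_i,\beta_r)$ for all $r$. This number is $1$ for $r=i$, it is $\frac12$ for $r=j+3$ and $r=k+3$, and it vanishes otherwise. In particular $\Lambda_i$ is dominant. From now on we specialize to $\omega_r=\beta_r\cdot p$, so that $\omega(\nu)=\bar\nu\cdot p$, and we write $J_{\Lambda,\nu}(p)$ and $B_n(p)$.

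\begin{corollary}\label{coeff}
The coefficients of the Kasner series are
\begin{equation}\label{closed}
c_{i,m}(p)=\sum_{\bar\nu=m}(-2)^{\nu_4+\nu_5+\nu_6}\,\langle M_\nu v_{\Lambda_i},M_\nu v_{\Lambda_i}\rangle .
\end{equation}
Let $c^+_{i,m}$ be the same sum with $2$ in place of $-2$. The series $F_i^+=\sum c^+_{i,m}Z^m$ satisfy \eqref{bilinear} with the minus sign on the right replaced by a plus sign. If $\Omega(n)>0$, then the coefficients of degree $2n$ are regular at $p$ and
\begin{equation}\label{cbound}
\sum_{|m|=2n}\big(|c_{i,m}(p)|+|c^+_{i,m}(p)|\big)\le e^{n(C+4B_n(p))}.
\end{equation}
If moreover $p$ is real, they satisfy $|c_{i,m}(p)|\le c^+_{i,m}(p)$. The coefficients of odd degree vanish.
\end{corollary}

\begin{proof}
We have $2\lambda_i-\beta_i=2\lambda_j+2\lambda_k$ and $2\lambda_i-\beta_{j+3}=2\lambda_i+2\lambda_j$, and likewise with $k$ in place of $j$. Writing $\tau_i=\tau_{\Lambda_i}$, Lemma~\ref{toda} therefore reads
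\[
\tau_iD^2\tau_i-(D\tau_i)^2=T_i\tau_j^2\tau_k^2+\tfrac12\tau_i^2\,(T_{j+3}\tau_j^2+T_{k+3}\tau_k^2).
\]
Substituting $T_i=Z_i^2$ and $T_{i+3}=\mp2Z_jZ_k$ gives \eqref{bilinear} and its variant, and \eqref{closed} follows by uniqueness. The remaining statements follow from Proposition~\ref{newton} and from the fact that $J_{\Lambda_i,\nu}(p)\ge0$ for real $p$.
\end{proof}

\begin{ex}
For $m=(3,1,0)$ we have $(m,m)=2$, but $\bar\nu=m$ forces $\nu=\alpha_1+\alpha_6$, which is not a root because $[f_1,f_6]=0$. The recursion \eqref{bilinear} gives
\[
(3p_1+p_2)^2c_{1,m}=-\frac{8p_1^2+2(p_1+p_2)^2-(p_1-p_2)^2}{4p_1^2(p_1+p_2)^2}.
\]
The numerator equals $(3p_1+p_2)^2$, so this divisor does cancel.
\end{ex}

The divisors which remain are controlled by the continued fraction of $u$. This is true even when $u$ is a quadratic irrational, in which case $m\cdot p$ can vanish for other $m$.

\begin{lemma}\label{arith}
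Let $p$ be given by \eqref{kasner} with $u$ irrational. If $\nu\in\Phi_+$ and $2|\nu|<q_{n+1}$, then $|\bar\nu\cdot p|\ge\kappa/(4q_{n+1}^2)$. In particular, all the $c_{i,m}$ and $c^+_{i,m}$ are regular at $p$. If $u$ is a Brjuno number, then $\sup_nB_n(p)<\infty$.
\end{lemma}

\begin{proof}
With $m=\bar\nu$ we have $m\cdot p=\kappa\phi(u)$, where
\[
\phi(X)=m_3X^2+(m_2+m_3-m_1)X+m_2 .
\]
This polynomial is nonzero, and its coefficients are at most $2|\nu|$ in absolute value. Its discriminant is $2(m,m)=2(\nu,\nu)$, which is $4$, $0$, or negative by Theorem~\ref{facts}(1). If it is negative, then $|\phi(u)|\ge1/(4m_3)$. Otherwise $\phi$ is a product of at most two nonzero integral factors $bX-a$ with $|b|<q_{n+1}$. Each factor satisfies $|bu-a|\ge1/(2q_{n+1})$, by the best approximation property of convergents. This proves the first assertion.

Let $n(\ell)$ be the largest $n$ with $q_n\le2^{\ell+2}$. Then $\log(1/\Omega(2^{\ell+1}))\le C+2\log q_{n(\ell)+1}$, where $C$ depends on $\kappa$, and
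\[
\sum_\ell2^{-\ell}\log q_{n(\ell)+1}\le8\sum_nq_n^{-1}\log q_{n+1}.\qedhere
\]
\end{proof}

To pass from small $Z$ to all $t\ge0$ we need some well-known properties of \eqref{einstein} (cf.\ \cite[\S1]{RT}). Put $S=x_1+x_2+x_3$, so that $\dot S=h$, and put $L=S+3\log h$.

\begin{lemma}\label{apriori}
A solution with initial datum in $\mathcal P$ exists and stays in $\mathcal P$ for all $t\ge0$. Along it $L$ is nondecreasing, $h^2+9e^{-2S/3}$ is nonincreasing, $\dot x$ is bounded, and $S\to\infty$. The proper time $\int_0^\infty a_1a_2a_3\,dt$ is finite.
\end{lemma}

\begin{proof}
We have $\dot h=-U$ and
\begin{equation}\label{Ubounds}
-3e^{-2S/3}\le U\le h^2/3.
\end{equation}
The upper bound holds because $U=\sigma(\dot x)$. In type VIII we have $U\ge0$. In type IX the lower bound follows from Schur's inequality
\[
\sum b_i^3+3b_1b_2b_3\ge\sum b_jb_k(b_j+b_k)\ge2\sum(b_jb_k)^{3/2}
\]
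with $b_i=|A_i|^{2/3}$. Both monotonicity statements follow from \eqref{Ubounds}. Hence $h$ is bounded above and $h\ge ce^{-S/3}$ with $c>0$. Then $\sum\dot x_i^2=h^2-2U$ is bounded, so the solution is global, and $\dot S\ge ce^{-S/3}$ forces $S\to\infty$. The proper time is $\int e^{-S/2}h^{-1}dS<\infty$.
\end{proof}

The equations are invariant under the scaling $a_i^2(t)\mapsto\kappa a_i^2(\kappa t)$. It acts on Kasner series by $(p,z)\mapsto(\kappa p,\kappa z)$, so we may normalize $\sum p_i=1$. Then $\sum p_i^2=1$ as well.

\begin{definition}
A pair $(p,z)$ is {\em small} if $p$ is a normalized Kasner vector with irrational parameter, the $z_i$ are real and nonzero, and
\[
\sum_{m\ne0}c^+_{i,m}(p)\,2^{|m|}\,|z^m|\le\tfrac1{10},\qquad i=1,2,3.
\]
\end{definition}

\begin{proposition}\label{global}
If $(p,z)$ is small, then the conclusions of Theorem~\ref{thm-conv} hold for $(p,z)$.
\end{proposition}

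\begin{proof}
The series $F_i(Z)$ and $F_i^+(|Z_1|,|Z_2|,|Z_3|)$ converge for $|t|<\log2$ and may be differentiated termwise there. At $t=0$ they differ from $1$ by at most $\frac1{10}$, and their derivatives are at most $\frac1{10}$ in absolute value. Near $t=0$ we may thus define
\begin{equation}\label{xfromF}
x_i=-\log|Z_i|+\log\frac{F_i}{F_jF_k},
\end{equation}
and we define $x_i^+$ from the $F_i^+$ in the same way. Then $x$ satisfies the first equation in \eqref{einstein}, while
\begin{equation}\label{plus}
\ddot x_i^+=(A_i^+)^2-(A_j^++A_k^+)^2,\qquad A_i^+=e^{-x_i^+}.
\end{equation}
These two systems conserve $\sigma(\dot x)-U$ and $\sigma(\dot x^+)-(\sum A_i^+)^2$, respectively. Each of these quantities is a power series in $Z$ over $\Q(p)$ which is killed by $D$. It therefore equals its constant term $\sigma(p)$, which vanishes for our $p$. Moreover $h=1-\sum D\log F_i\ge\frac23$ at $t=0$, and the same bound holds for $h^+=\sum\dot x_i^+$. In particular the datum of $x$ lies in $\mathcal P$.

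Now continue $x^+$ as a solution of \eqref{plus}. Since $\sigma(\dot x^+)>0$, we have $\sum(\dot x_i^+)^2<(h^+)^2$, so $h^+$ stays positive. Since $\dot h^+=-(\sum A_i^+)^2<0$, the velocity is bounded. Hence $x^+$ exists and is real analytic for all $t\ge0$. Near $t=0$,
\begin{equation}\label{positive}
e^{\lambda_i\cdot x^+(t)}=\sum_mc^+_{i,m}(p)\,|z_jz_k|^{1/2}|z^m|\;e^{t(\lambda_i-m)\cdot p},
\end{equation}
and all the coefficients are nonnegative. The terms with nonpositive exponent converge for all $t\ge0$, and their sum is analytic for $t>0$. To the other terms we apply Landau's theorem: the Laplace transform of a positive measure is singular at the real point of its abscissa of convergence, if that abscissa is finite \cite[Ch.~II, Theorem~5b]{W}. The left side of \eqref{positive} has no singularity on $[0,\infty)$, so the series converges for all $t\ge0$.

By Corollary~\ref{coeff}, the series \eqref{positive} dominates \eqref{series} term by term. Thus \eqref{series} converges absolutely for $t\ge0$, and its sum is analytic there. Near $t=0$ it equals $e^{\lambda_i\cdot x(t)}$. The solution $x$ is analytic on $[0,\infty)$ by Lemma~\ref{apriori}, so the equality persists for all $t\ge0$.
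\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-conv}]
Normalize $p$. By Lemma~\ref{arith} and \eqref{cbound}, the $F_i^+$ converge in a neighborhood of $Z=0$. Hence $(p,z)$ is small when the $|z_i|$ are nonzero and sufficiently small, and Proposition~\ref{global} applies.
\end{proof}

\section{Almost every solution is a Kasner series}\label{sec:ae}

We use the scale-invariant variables
\[
y=\dot x/h,\qquad N_i=A_i/h,\qquad \xi_i=-\log|N_i|=x_i+\log h,
\]
so that $L=\xi_1+\xi_2+\xi_3$. With $S$ as the time variable, they satisfy
\begin{equation}\label{normalized}
\frac{d\xi_i}{dS}=y_i-U(N),\qquad \frac{dy_i}{dS}=N_i^2-(N_j-N_k)^2+U(N)\,y_i .
\end{equation}
Write $\dot x=\frac h3(1,1,1)+\varrho\,\mathbf e_\theta$, where $\mathbf e_\theta$, $\theta\in\mathbb T=\R/2\pi\Z$, runs over the unit circle orthogonal to $(1,1,1)$. Then $\sigma(\dot x)=h^2/3-\varrho^2/2$. Off the null set $\varrho=0$, the variables $(\xi,\theta,h)$ are coordinates on $\mathcal P$, and scaling changes only $h$. The equations of motion preserve $dx\,d\dot x$ and $\sigma(\dot x)-U$. Hence the flow $\varphi_t$ on $\mathcal P$ preserves the Liouville measure $\delta(\sigma(\dot x)-U)\,dx\,d\dot x$, which is a constant multiple of
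\[
d\operatorname{vol}=d\xi\,d\theta\,dh .
\]

The normalized Kasner vectors are $p(\theta)=\frac13(1,1,1)+\sqrt{2/3}\,\mathbf e_\theta$. For an integer $s\ge s_0$, where $s_0$ is a large absolute constant, put $\gamma=e^{-s/100}$ and
\[
\Theta_s=\{\theta\in\mathbb T:\ |m\cdot p(\theta)|\ge\gamma|m|^{-6}\ \text{ for all nonzero } m\in\Z_{\ge0}^3\}.
\]
The corresponding Kasner parameters are irrational. We have $m\cdot p(\theta)=|m|/3+b\cos(\theta-\theta_0)$ for some $b$ and $\theta_0$ depending on $m$. The inequality for $m$ can therefore fail only if $|b|\ge|m|/6$, and then it fails on a set of measure $O(\gamma^{1/2}|m|^{-7/2})$. Summing over $m$, we obtain
\begin{equation}\label{theta}
\operatorname{meas}(\mathbb T\setminus\Theta_s)=O(e^{-s/200}).
\end{equation}

\begin{lemma}\label{density}
Let $s\ge s_0$. If $\theta\in\Theta_s$ and $z_i=\varepsilon_ie^{-\zeta_i}$ with all $\zeta_i\ge s-1$, then $(p(\theta),z)$ is small. Let $\mathcal G_s\subset\R^3\times\mathbb T$ be the set of $(\xi,\theta)$-coordinates of the resulting solutions at $t=0$. Then $\mathcal G_s$ is $\sigma$-compact, and for every unit cube $Q\subset[s,\infty)^3$,
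\[
\operatorname{meas}\big((Q\times\mathbb T)\setminus\mathcal G_s\big)\le Ce^{-s/200},
\]
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Suppose that $p\in\C^3$ lies within $r_n=\frac12\gamma(2n)^{-7}$ of $p(\Theta_s)$ in the maximum norm. Then $|m\cdot p|\ge\frac12\gamma|m|^{-6}$ for $0<|m|\le2n$, and so $B_n(p)\le C+2\log(1/\gamma)$. By \eqref{cbound}, the coefficients of degree $2n$ are holomorphic and bounded by $(C\gamma^{-8})^n$ on this neighborhood. For two points of $p(\Theta_s)$ at distance less than $r_n/2$ we use Cauchy's estimate, and for more distant points we use the bound itself. This shows that these coefficients are Lipschitz on $\Theta_s$, with constant at most $(C\gamma^{-9})^n$ after enlarging $C$.

On the other hand, $|z^m|\le e^{(2-2s)n}$ for $|m|=2n$. If $s_0$ is large, it follows that $(p(\theta),z)$ is small. It also follows that the values of $F_i-1$ and $DF_i$ at $t=0$ have supremum and Lipschitz constant $O(e^{-s})$, as functions of $(\zeta,\theta)\in[s-1,\infty)^3\times\Theta_s$. By \eqref{xfromF}, the coordinates of the solution at $t=0$ differ from $(\zeta,\theta)$ by a smooth function of $\theta$ and of these six values, which vanishes when the six values do. Thus $\mathcal G_s$ is the image of $[s-1,\infty)^3\times\Theta_s$ under a map $\mathrm{id}+\psi$, where $\psi$ has supremum and Lipschitz constant $O(e^{-s})$. In particular $\mathcal G_s$ is $\sigma$-compact.

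Extend each component of $\psi$ to $\R^3\times\mathbb T$ with the same bounds. By the contraction principle, every point of $Q\times\mathbb T$ is the image under $\mathrm{id}+\psi$ of a point $(\zeta,\theta)$ at distance less than $1$ from it. If the point is not in $\mathcal G_s$, then $\theta\notin\Theta_s$. Since $\mathrm{id}+\psi$ is $2$-Lipschitz, the estimate follows from \eqref{theta}.
\end{proof}

To use this lemma we need to know that solutions come close to the Kasner circle. We quote the result from which Ringstr\"om deduces curvature blow-up. His variables are constant multiples of the $N_i$ and linear coordinates of $y$.

\begin{theorem}[\cite{R1}]\label{ringstrom}
Consider a solution of type VIII or IX with initial datum in $\mathcal P$, for which no two of the $A_i$ are identically equal. Then there is a sequence of times tending to $\infty$ along which $N\to0$ and $y\to p$, where $p$ is a normalized Kasner vector other than $(1,0,0)$, $(0,1,0)$, and $(0,0,1)$.
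\end{theorem}

\noindent
We call such solutions {\em generic}. The others are the rotationally symmetric ones, and their data form a null set.

The exceptional sets in Lemma~\ref{density} have infinite total measure, because there are infinitely many cubes for each $s$. We compensate for this by showing that $h$ is small. Misner \cite{M2} argued that $hS$ is an adiabatic invariant, and the next lemma is a rigorous upper bound of that kind.

\begin{lemma}\label{decay}
For each solution with initial datum in $\mathcal P$ there is a constant $C$ with the following property. If $0<\eta\le1$, then
\[
h\le\frac{C\log S}{\eta S}
\]
at every sufficiently late time at which $y_j+y_k\ge\eta$ for all three pairs $j,k$.
\end{lemma}

\begin{proof}
All constants in this proof may depend on the solution. Let $S_1$ be the value of $S$ at the time in question. We may assume that $h\ge1/S_1$ at that time.

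We first bound the $x_i$ from below for $S\le S_1$. By Lemma~\ref{apriori}, we have $h^2\ge S_1^{-2}-9e^{-2S/3}\ge\frac12S_1^{-2}$ for $6\log S_1\le S\le S_1$. Hence $e^{-2L/3}=e^{-2S/3}h^{-2}\le2S_1^2e^{-2S/3}$ in this range. For smaller $S$ the function $e^{-2L/3}$ is bounded. Therefore
\[
\int_{S(0)}^{S_1}e^{-2L/3}\,dS\le C\log S_1 .
\]
With $b=\dot x_j+\dot x_k$ we have $U=\sigma(\dot x)\le(h-b)b+b^2/4\le hb$. By \eqref{Ubounds}, this gives $d(x_j+x_k)/dS\ge-3e^{-2L/3}$. Thus $|A_jA_k|\le S_1^C$ for $S\le S_1$. Since $\sum A_i^2=U+2\sigma(A)$ and $U\le h^2/3$ is bounded above, we also get $|A_i|\le S_1^C$. We may therefore choose $K=C\log S_1$ so that $\tilde x_i:=x_i+K\ge2$ for $S\le S_1$.

Now consider
\[
I=\sum_i\tilde x_i\,(\dot x_j+\dot x_k).
\]
We have $\ddot x_j+\ddot x_k=-2A_i(A_i-A_j-A_k)$ and $\sigma(\dot x)=U=\sum A_i(A_i-A_j-A_k)$. Hence
\[
\dot I=-2\sum_i(\tilde x_i-1)A_i(A_i-A_j-A_k)\le-2\sum_ig_i\,(|A_i|-|A_j|-|A_k|),
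\]
where $g_i=(\tilde x_i-1)e^{-x_i}$. At a given time, label the indices so that $x_1\le x_2\le x_3$. The function $(x+K-1)e^{-x}$ decreases for $x+K\ge2$, so $g_1\ge g_2$. It follows that
\begin{align*}
\dot I&\le-2(g_1-g_2)(|A_1|-|A_2|)+2(g_1+g_2)|A_3|+2g_3(|A_1|+|A_2|)\\
&\le8\tilde x_3|A_1A_3|\ \le\ 8\tilde x_3|A_1|^{1/2}e^{-S/2}.
\end{align*}
Here $\tilde x_3\le S+3K$, and $h\ge ce^{-S/3}$. Thus $dI/dS\le S_1^Ce^{-S/6}$. If $C'$ is large enough, then $I$ increases by at most $1$ between $S=C'\log S_1$ and $S=S_1$. At $S=C'\log S_1$ we have $I=O(\log S_1)$, because $\dot x$ is bounded and $0<\tilde x_i\le S+3K$. At $S=S_1$ we have $I\ge\eta h\sum\tilde x_i\ge\eta hS_1$. The Lemma follows.
\end{proof}

Let $\mathcal K\subset\mathcal P$ be the set on which all $\xi_i\ge s_0$, the two smallest of the $\xi_i$ differ by at most $1$, and $h\le L^{-2/3}$.

\begin{lemma}\label{visits}
Along a generic solution, the set of values of $S$ at which the solution lies in $\mathcal K$ has infinite measure.
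\end{lemma}

\begin{proof}
Take a sequence of times and a vector $p$ as in Theorem~\ref{ringstrom}. No coordinate of $p$ vanishes and exactly one is negative, say $p_1$. Choose $c>0$ with $|p_i|\ge3c$ for all $i$. As long as $\max|y_i-p_i|\le c$ and $\min\xi_i$ is large, \eqref{normalized} gives
\[
\frac{d\xi_1}{dS}\le-c,\qquad \frac{d\xi_2}{dS},\ \frac{d\xi_3}{dS}\ge c,\qquad
\Big|\frac{d\xi_i}{dS}\Big|\le2,\qquad \frac{dy}{dS}=O(e^{-2\min\xi_i}).
\]
From each time in the sequence, follow the solution forward if $\xi_1>\min(\xi_2,\xi_3)$ and backward otherwise, until $\xi_1=\min(\xi_2,\xi_3)$. In both cases $\min\xi_i$ increases at rate at least $c$ along the way. The total change in $y$ therefore tends to zero along the sequence, and the displayed inequalities remain valid until equality is reached.

We obtain values $S_n$ of $S$ at which the two smallest $\xi_i$ are equal, and along which $\min\xi_i\to\infty$ and $y\to p$. Since $L$ is nondecreasing and $L(S_n)\to\infty$, we have $S_n\to\infty$. For large $n$, the first two conditions defining $\mathcal K$ hold on $[S_n,S_n+\frac14]$. Since $p_j+p_k=1-p_i>0$, Lemma~\ref{decay} applies on these intervals with a fixed $\eta$. It gives $h\le S^{-2/3}$ for large $n$. Then $0<L\le S$, so the third condition holds too.
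\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-main}]
Let $\mathcal B\subset\mathcal P$ be the set of data for which the coordinates $(\xi,\theta)$ of the solution stay outside $\bigcup_{s\ge s_0}\mathcal G_s$ for all $t\ge0$. This is a forward invariant Borel set. For a datum outside $\mathcal B$, a scaling and a time translation turn the solution into the one attached to a small pair. Both operations preserve the form \eqref{series}. By Proposition~\ref{global}, it therefore suffices to show that $\operatorname{vol}(\mathcal B)=0$.

Let $g$ be the function equal to $h$ on $\mathcal B\cap\mathcal K$ and to zero elsewhere. Cover the projection of $\mathcal K$ to $\xi$-space by unit cubes with integral vertices. The lowest vertex of each cube has, in some order, coordinates $s\le s'\le s''$ with $s\ge s_0$ and $s'\le s+2$. On such a cube $L\ge s''$, and $\int_0^{L^{-2/3}}h\,dh=\frac12L^{-4/3}$. Lemma~\ref{density} therefore gives
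\[
\int_{\mathcal P}g\ d\operatorname{vol}\le C\sum_{s\ge s_0}e^{-s/200}\sum_{s''\ge s}(s'')^{-4/3}<\infty .
\]
Let $E\subset\mathcal P$ be compact. Since $\dot S=h>0$ on $\mathcal P$, and $h$ is bounded below on $E$, every orbit spends a total time of at most some constant $C_E$ in $E$. As the flow is injective and preserves volume, Tonelli's theorem yields
\[
\int_E\int_0^\infty g(\varphi_tw)\,dt\ d\operatorname{vol}(w)\le C_E\int_{\mathcal P}g\ d\operatorname{vol}<\infty .
\]
Hence the inner integral is finite for almost every $w\in\mathcal P$. For $w\in\mathcal B$, however, it is the measure of the set of $S$ at which the solution lies in $\mathcal K$, because $h\,dt=dS$. By Lemma~\ref{visits} this is infinite whenever $w$ is generic. Thus $\mathcal B$ is a null set.
\end{proof}

\section{The Kasner map}\label{sec:sym}

For $r\le3$, let $\mathsf s_r$ denote the reflection $\mu\mapsto\mu-(\mu,\beta_r)\beta_r$. We use the same letter for its transpose, which acts on $p$, and for the reflection of $\mathfrak h$ in $\alpha_r$. Thus $\mathsf s_1p$ is the vector $p'$ in \eqref{bkl}. It is convenient to index the coefficients by their exponents. We put $\tilde c_{i,\mu}=c_{i,m}$ if $\mu=\lambda_i-m$ with $m\in\Z^3_{\ge0}$, and $\tilde c_{i,\mu}=0$ for the other $\mu\in\lambda_i+\Z^3$.

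\begin{lemma}\label{weyl}
For $r\le3$ we have the identity of rational functions
\[
\tilde c_{i,\mathsf s_r\mu}(\mathsf s_rp)=(\beta_r\cdot p)^{-2(\mu,\beta_r)}\,\tilde c_{i,\mu}(p).
\]
\end{lemma}

\begin{proof}
We return to a general $P\in\mathfrak h$, and assume that the $\omega_{r'}=(\alpha_{r'},P)$ are linearly independent over $\Q$. Write $M(P)$ for \eqref{Mdef}, and put $b=\omega_r$ and $V=V(\Lambda_i)$. Call $|\nu|-\nu_r$ the {\em level} of the weight $\Lambda_i-\nu$. By Theorem~\ref{facts}(2), each level of $V$ is a finite-dimensional module over the copy of $\mathfrak{sl}_2$ generated by $e_r$ and $f_r$. Hence
\[
G=M(\mathsf s_rP)\,e^{-be_r}\,M(P)^{-1}
\]
acts on the direct product of the weight spaces of $V$, and none of its factors lowers the level.

A computation in $\mathfrak{sl}_2$ shows that $e^{-b\ad e_r}(P+f)=\mathsf s_rP+f$. Together with \eqref{conj}, this gives $GP=(\mathsf s_rP)G$. Since $P$ separates the weights, $G$ maps each $V_\mu$ to $V_{\mathsf s_r\mu}$. In particular $G$ preserves the level, so it equals the product of the level-preserving parts of its factors. By \eqref{Mdef}, this product is
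\[
G=e^{f_r/b}\,e^{-be_r}\,e^{f_r/b},
\]
which is the action of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\left(\begin{smallmatrix}1/b&0\\0&b\end{smallmatrix}\right)\in SL_2(\R)$. On $V_\mu$ it is $b^{-(\mu,\alpha_r)}$ times an isometry.

Now $GM(P)v_{\Lambda_i}=M(\mathsf s_rP)v_{\Lambda_i}$. If $\mu=\Lambda_i-\nu$ is a weight and $\mathsf s_r\mu=\Lambda_i-\nu'$, it follows that
\[
J_{\Lambda_i,\nu'}(\mathsf s_rP)=b^{-2(\mu,\alpha_r)}J_{\Lambda_i,\nu}(P).
\]
Both sides are rational in $\omega$, so we may specialize to $\omega_{r'}=\beta_{r'}\cdot p$. The reflection does not change $\nu_4,\nu_5,\nu_6$, and the Lemma follows from \eqref{closed}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm-sym}]
Put $\zeta_i=-\log|z_i|$. The term of $a_ja_k$ with exponent $\mu=\lambda_i-m$ is
\[
\varepsilon^m\,\tilde c_{i,\mu}(p)\,e^{\mu\cdot(\zeta+tp)}.
\]
The substitution \eqref{bkl} preserves the signs of the $z_i$, and it replaces $\zeta$ by $\zeta'=\mathsf s_1\zeta-\log(4p_1^2)\,(1,-1,-1)$. Since $\mu\cdot(1,-1,-1)=(\mu,\beta_1)$, we get
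\[
e^{(\mathsf s_1\mu)\cdot(\zeta'+tp')}=(2p_1)^{2(\mu,\beta_1)}\,e^{\mu\cdot(\zeta+tp)}.
\]
This factor cancels the one in Lemma~\ref{weyl}. Replacing $\mu$ by $\mathsf s_1\mu$ changes $m$ by an integer multiple of $(2,0,0)$, and so leaves $\varepsilon^m$ unchanged. Thus the term with exponent $\mathsf s_1\mu$ for $(p',z')$ equals the term with exponent $\mu$ for $(p,z)$.
\end{proof}

Finally, Lemma~\ref{weyl} shows that irrationality alone would not suffice in Theorem~\ref{thm-conv}.

\begin{proposition}\label{diverge}
There is a dense $G_\delta$ set of irrational $u$ such that, for the vectors \eqref{kasner}, for every $z$ with nonzero coordinates, and for every $t$, at least one of the series \eqref{series} has unbounded terms.
\end{proposition}

\begin{proof}
By scaling we may take $\kappa=1$. The reflections act on $u$ by $u\mapsto-u$, $u\mapsto-2-u$, and $u\mapsto-u/(1+2u)$. These are the reflections in the sides of the ideal triangle with vertices $-1,0,\infty$, and they generate the Farey tessellation. Given a rational number $u_0$, there is thus a reduced word $\mathsf s_{r_2}\cdots\mathsf s_{r_n}$ which carries its Kasner vector to one with two zero coordinates. Let $r_1=i$ be the index of one of these coordinates, chosen different from $r_2$.

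Put $\mu_0=\lambda_i$, $\mu_\ell=\mathsf s_{r_\ell}\mu_{\ell-1}$, and $d_\ell=(\mu_{\ell-1},\beta_{r_\ell})$. Then $d_1=1$. All $d_\ell$ are nonnegative, since $\lambda_i$ is dominant and $\mathsf s_{r_n}\cdots\mathsf s_{r_1}$ is reduced. Lemma~\ref{weyl} gives
\[
\tilde c_{i,\mu_n}(p)=\prod_{\ell=1}^n\big(\beta_{r_\ell}\cdot\mathsf s_{r_{\ell+1}}\cdots\mathsf s_{r_n}p\big)^{-2d_\ell}.
\]
This is the reciprocal of a nonzero polynomial in $u$ which vanishes at $u_0$. Hence every rational number is a pole of some coefficient.

For each integer $R\ge1$, consider the set of irrational $u$ such that $|c_{i,m}(p)|>R^{|m|}$ for some $i$ and some $m\ne0$. It is open in $\R\setminus\Q$ by Lemma~\ref{arith}, and it is dense by what we have just shown. By Baire's theorem, the intersection of these sets has the required property.
\end{proof}

\end{document}
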